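\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmBd}{Theorem B$^{\dagger}$}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newcommand{\Z}{\mathbf{Z}}\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}\newcommand{\HH}{\mathbf{H}}
\newcommand{\Af}{\mathbb{A}_f}\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\p}{\mathfrak{p}}\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\lk}{\mathrm{lk}}
\newcommand{\tors}{\mathrm{tors}}\newcommand{\Ann}{\mathrm{Ann}}
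\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Linking numbers and torsion Jacquet--Langlands]{Linking numbers and a Hecke-equivariant\\ torsion Jacquet--Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two manifolds of a Jacquet--Langlands pair over an imaginary quadratic field, one of them split, carry explicit cycles whose Hecke translates have equal linking numbers. We prove this, and deduce that their integral homology groups are isomorphic as Hecke modules wherever the cycles generate. We prove that they do generate in Hida and Taylor--Wiles families through any cohomological newform, for all but finitely many residue characteristics.
\end{abstract}
\maketitle

\section{Introduction}

Calegari and Venkatesh \cite{CV} proved that the torsion homology groups of certain incommensurable arithmetic $3$-manifolds have matching \emph{orders}. They conjectured that the matching persists at each non-Eisenstein maximal ideal of the Hecke algebra, and that generically it comes from an isomorphism of Hecke modules \cite[\S2.2]{CV}. Their tool, analytic torsion, does not see Hecke operators. Our aim is to bring these operators into the comparison.

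We replace the order of the torsion by its \emph{linking form}. A linking number can be computed by analysis on the manifold. It is also bilinear, so a Hecke operator can be inserted in it, and its fractional part depends only on torsion homology classes. A relative trace formula then becomes a statement about Hecke eigenvalues modulo $\ell$.

\subsection{Statement of results}\label{ss:results}
Let $F$ be an imaginary quadratic field and $D$ a quaternion division algebra over $F$. Let $\dd$ be the product of the primes ramified in $D$, fix two of them $\p,\q$, and let $\n$ be an ideal prime to $\dd$. Let $Y=Y_0(\n\dd)$ and $Y'=Y_0'(\n)$ be the adelic quotients of $\HH^3$ attached to $\PGL_2$ and to $D^\times/F^\times$. The abstract Hecke algebra $\T=\Z[T_v:v\nmid\n\dd]$ and the Atkin--Lehner involution $w=w_\q$ act on the homology of both.

Call a pair $(\chi_1,\chi_2)$ of quadratic idele class characters \emph{admissible} if their conductors are nontrivial, prime to each other and prime to $\n\dd$, and
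\[
\chi_1(v)=\chi_2(v)\quad(v\mid\n),\qquad \chi_1(v)=-\chi_2(v)\quad(v\mid\dd).
\]
The quadratic field $E/F$ cut out by $\eta=\chi_1\chi_2$ then embeds in $D$. In \S\ref{s:notation} we attach to the pair three classes
\[
Z_1,Z_2\in H_1(Y,\Z[\tfrac16]),\qquad Z'\in H_1(Y',\Z[\tfrac16]).
\]
Here $Z_i$ is the modular symbol $\{0,\infty\}$ twisted by $\chi_i$. The class $Z'$ is the sum of the closed geodesics attached to the ideal classes of $E$, weighted by the genus character $\chi_1\circ N_{E/F}$.

\begin{thmA}[Proved in \S\ref{ss:proofA}]
Let $(\chi_1,\chi_2)$ be admissible, and let $t_1,t_2\in\T$ annihilate $H_1(Y,\Q)$. Then
\[
\lk_Y(t_1Z_1,\,wt_2Z_2)=\pm\,\lk_{Y'}(t_1Z',\,wt_2Z')\qquad\text{in }\Q/\Z[\tfrac16],
\]
with a sign independent of $t_1$ and $t_2$.
\end{thmA}

Suppose that $H_1(Y,\Q)=0$, as in Theorem A of \cite{CV}. Then $t_1,t_2$ are arbitrary, and we obtain a single linear functional on $\T$ that factors through the Hecke algebras of both manifolds. Every maximal ideal in its support occurs in the torsion of both.

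For a comparison of whole modules we must remove oldforms. For $v\mid\dd$ put $Y^{(v)}=Y_0(\n\dd/v)$, with degeneracy maps $\alpha_v$ and $\beta_v=\alpha_vw_v$ from $Y$. Fix a prime $\ell>3$, and form the following submodules and subquotient of $H_1(Y,\Z_\ell)$:
\[
N_i=\bigcap_{v\mid\dd}\ker\bigl(\beta_{v*}-\chi_i(v)\alpha_{v*}\bigr),\quad
O_i=\sum_{v\mid\dd}\operatorname{im}\bigl(\beta_v^*+\chi_i(v)\alpha_v^*\bigr),\quad
M_i=N_i/(N_i\cap O_i).
\]
We shall see that $Z_i\in N_i$. If a maximal ideal $\m$ occurs in no $H_1(Y^{(v)},\Z_\ell)$, then $M_{i,\m}$ is just $H_1(Y,\Z_\ell)_\m$.

\begin{thmB}[Proved in \S\ref{ss:proofB}]
Let $\m\subset\T$ be a non-Eisenstein maximal ideal of residue characteristic $\ell>3$, with $H_1(Y^{(v)},\Z_\ell)_\m$ finite for all $v\mid\dd$. Put $H'=H_1(Y',\Z_\ell)_\m$.
\begin{enumerate}
\item If $Z'$ generates the Hecke module $H'$, then $\Ann(M_{i,\m})\subset\Ann(H')$ for $i=1,2$.
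\item If $Z_1$ generates $M_{1,\m}$ and $Z_2$ generates $M_{2,\m}$, then the reverse inclusions hold.
\item If both hypotheses hold, then $M_{1,\m}\cong H'\cong M_{2,\m}$ as Hecke modules.
\end{enumerate}
\end{thmB}

Annihilators are taken in $\T\otimes\Z_\ell$. If $\m$ is old for at most one prime of $\dd$, part (3) identifies $H'$ with the $\dd$-new quotient of \cite{CV}, as they predict (\S\ref{ss:new}). Their numerical theorem lets us dispense with any hypothesis on $Y'$:

\begin{thmBd}[Proved in \S\ref{ss:proofBd}]
Suppose that $\dd=\p\q$, that $\n$ is squarefree, that $H_1(Y,\Q)=0$, and that $\ell\nmid 6\prod_{v\mid\n\dd}(Nv^2-1)$. Suppose that for each $\m$ of residue characteristic $\ell$ there is an admissible pair such that $Z_i$ generates $M_{i,\m}$ for $i=1,2$. Then $H_1(Y',\Z_\ell)_\m\cong M_{1,\m}$ as Hecke modules, for each such $\m$ and pair.
\end{thmBd}

Finally, there are families in which generation can be proved. Let $Q$ be a finite set of primes $v\nmid\n\dd$, each satisfying $v\mid\ell$ or $Nv\equiv1\pmod\ell$, and choose exponents $n_v\ge1$. Add $\Gamma_0(\prod v^{n_v})$-structure to $Y$ and $Y'$, and pass to the $\Gamma_1$-type covers whose group $\Delta$ is the largest $\ell$-quotient of $\prod(\OO_F/v^{n_v})^\times$. Call the results $Y_Q$ and $Y'_Q$. Their Hecke algebra $\T_Q$ has $U_v$ in place of $T_v$ for $v\in Q$, and contains $\Delta$.

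\begin{thmC}[Proved in \S\ref{s:raising}]
Let $\pi$ be a cuspidal representation of $\PGL_2/F$ of conductor $\n\dd$ that contributes to $H^1(Y,\C)$. For all but finitely many primes $\lambda\mid\ell$ of its Hecke field, the following holds for every $Q$ and all $n_v$. Let $\m\subset\T_Q$ be a maximal ideal whose $T_v$-eigenvalues are those of $\pi$ modulo $\lambda$, with $U_v(U_v^2-1)\notin\m$ for $v\in Q$. Then
\[
H_1(Y_Q,\Z_\ell)_\m\cong H_1(Y'_Q,\Z_\ell)_\m\qquad\text{as $\T_Q$-modules.}
\]
\end{thmC}

When $Q$ is the set of primes above $\ell$, it follows that the Hida families through $\pi$ on the two groups have the same Hecke algebra. These families are torsion over the Iwasawa algebra \cite{Hi}, and such a family may have only finitely many classical points \cite{CM,Se}. So one cannot obtain this by interpolating the classical correspondence, as is done over $\Q$ in \cite{Ch}.

\emph{We do not prove the conjecture of \cite{CV} in full.} Theorems A and C are unconditional. The generation hypothesis of Theorems B and B$^\dagger$ is decided by a finite computation for a given admissible pair, but we cannot prove that a suitable pair always exists; see \S\ref{s:questions}.

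\subsection{An example}
Take $F=\Q(\sqrt{-2})$, $\dd=(3)$, $\n$ of norm $569$, and $\ell=554209$. By Dunfield's tables in \cite[Chapter 9]{CV}, $H_1(Y,\Q)=0$, both $H_1(Y,\Z_\ell)$ and $H_1(Y',\Z_\ell)$ have order $\ell$, and there is no $\ell$-torsion at lower level. Theorem A says that $Z'$ is nonzero in this group if and only if $Z_1$ and $Z_2$ are both nonzero. This is Waldspurger's criterion for a torsion class. If it happens for a single admissible pair, then all the $T_v$-eigenvalues of the two classes agree. We have not carried out that computation.

\subsection{Earlier work}
Bartel and Page \cite{BP} compare torsion Hecke-equivariantly for Vign\'eras pairs, using the fact that those are commensurable. For Shimura varieties there are geometric mod $\ell$ correspondences, such as \cite{vHS}. We know of no earlier Hecke-equivariant transfer of general torsion classes between $Y$ and $Y'$.

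The comparison of double cosets in \S\ref{s:count} is that of Jacquet's proof \cite{Ja} of Waldspurger's theorem \cite{Wa}. Its unramified case is Jacquet's fundamental lemma. We give the details because we need exact integral identities at every place. Genus cycles were used in \cite[Chapter 5]{CV} to study regulators. Christensen \cite{C1,C2} relates linking numbers of geodesics to Siegel modular forms, and also computes them through transgression forms. Combes \cite{Co} studies periods of torsion classes numerically. Lemma \ref{l:control} is the usual level-changing argument of Hida theory and of the Taylor--Wiles method \cite{Hi,CG}.

\subsection{A guide to the paper}
Section \ref{s:notation} defines the cycles. Section \ref{s:linking} expresses linking numbers as limits of finite sums over pairs of geodesics. Section \ref{s:count} shows that these sums agree on $Y$ and $Y'$. Sections \ref{s:compare} and \ref{s:raising} draw the consequences for homology.

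\section{Notation}\label{s:notation}

\subsection{Level structures}
Put $G=\PGL_2/F$ and $G'=D^\times/F^\times$, and identify $G'_v$ with $G_v$ for $v\nmid\dd$. Write $\nu$ for the determinant or the reduced norm, modulo squares. Let $A\subset G$ be the torus of matrices $a(y)=\mat y001$, and let $A'=E^\times/F^\times\subset G'$. Identify $G'(\C)$ with $\PGL_2(\C)$ so that $A'(\C)=A(\C)$. At a fixed place $v$ we write $\OO$ for the integers and $\varpi$ for a uniformizer.

From now on we allow a set $Q$ as in Theorem C, prime to the conductors of the $\chi_i$. We omit it from the notation until \S\ref{s:raising}. The level $K=\prod K_v$ is of type $\Gamma_0(\n\dd)$ outside $Q$, and for $v\in Q$ it is
\[
K_v=\{\mat abcd\in\PGL_2(\OO):c\in\varpi^{n_v}\OO,\ a/d\in V\},\qquad V=\ker(\OO^\times\to\Delta).
\]
The level $K'$ is the same, except that for $v\mid\dd$ it is the subgroup of $G'_v$ on which $\nu$ has even valuation.

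A double coset $K_vhK_v=\coprod h_iK_v$ acts by $gK_v\mapsto\sum gh_iK_v$. The operators $T_v$ and $U_v$ come from $a(\varpi)$, and $\langle u\rangle\in\Delta$ comes from $a(u)$. Let $W$ be the product over $v\in Q$ of the involutions $W_v=\mat01{\varpi^{n_v}}0$. The adjoint of $t\in\T$ is $WtW$.

\subsection{Chains}
Let $R=\Z[1/6]$. The finite subgroups of $G(F)$ and $G'(F)$ have order invertible in $R$. So orbifold homology over $R$ is the homology of the underlying oriented $3$-manifold.

A chain on $Y$ can be regarded as a chain on $\HH^3\times G(\Af)/K$ modulo $G(F)$. By summing its translates, it can also be regarded as a $G(F)$-invariant locally finite chain, hence as a current. We use the first description for a domain of integration and the second for an integrand. For disjoint cycles with torsion classes, $\lk(c_1,c_2)=\Sigma\cdot c_2\in\Q/R$, where $\Sigma$ is a rational chain with boundary $c_1$. The pairing
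\[
[c_1,c_2]=\lk(c_1,Wc_2)
\]
is symmetric and $\T$-bilinear. The same conventions apply to $Y'$.

Call a chain on $Y$ \emph{balanced} if, high in each cusp, it is the product of a vertical half-line with a chain $b$ on the cusp torus $\C/\Lambda$, and every translation-invariant form has integral zero over $b$. On $Y'$ the condition is empty.

\subsection{Toric cycles}
Let $\LL$ be the oriented geodesic from $0$ to $\infty$. Let $\Phi:G(\Af)/K\to\Z$ be supported on finitely many $A(\Af)$-orbits, with $\Phi(a(y)g)=\chi_i(y)\Phi(g)$. Put
\[
Z(\Phi)=\sum_{\delta\in G(F)/A(F)}\ \sum_{g\in G(\Af)/K}\Phi(\delta^{-1}g)\,(\delta\LL\times g).
\]
This is a finite sum of geodesics between cusps of $Y$. Likewise a function $\Phi'$ on $G'(\Af)/K'$ that transforms under $A'(\Af)$ by $\chi_1\circ\nu=\chi_2\circ\nu$ gives a finite sum $Z(\Phi')$ of closed geodesics. The construction commutes with Hecke operators and degeneracy maps.

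\begin{lemma}\label{l:caps}
In each cusp, the endpoints of $Z(\Phi)$ form the boundary of an $R$-chain $b$ on the cusp torus with $\int_b dz=0$. In particular $Z(\Phi)$ is balanced.
\end{lemma}

\begin{proof}
Consider the cusp $(\infty,g)$, and put $\Phi^\flat=\Phi-\Phi(\mat0110\,\cdot)$. This function has the same equivariance as $\Phi$. The vertical line over $z\in F/\Lambda$ has multiplicity $\mu(z)=\Phi^\flat(\mat1{-z}01g)$.

Let $\chi_i$ be ramified at $v$. Since $K_v$ is maximal, we may translate by $F$ and assume $g_v\in A_v$. Then $y\in\OO_v^\times$ acts on the $v$-primary part of $F/\Lambda$, and $\mu(yz)=\chi_{i,v}(y)\mu(z)$. Hence $\sum\mu(z)=0$, and $\sigma=\sum\mu(z)z$ satisfies $y\sigma=\chi_{i,v}(y)\sigma$. So the part of $\sigma$ away from $v$ is killed by $2$. Its $v$-part is killed by every $y^2-1$, and hence by $24$ (take $y=2$ or $5$).

Thus an integral chain bounding $\mu$ has period in $\frac1{24}\Lambda$, and we can correct it by an $R$-cycle. Finally we average over the rotations of the cusp.
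\end{proof}

Cut off the ends of $Z(\Phi)$ and close it up with these chains $b$. This gives a class in $H_1(Y,R)$. The class does not depend on the choice of $b$, because a $1$-cycle on the torus with period zero is a boundary. It is therefore compatible with Hecke operators and degeneracy maps. If the class is torsion, then $Z(\Phi)$ bounds a balanced rational $2$-chain that enters only the cusps entered by $Z(\Phi)$: take a chain bounding the closed-up cycle, and add the vertical strips over the $b$.

\subsection{The weights}\label{ss:weights}
We put $Z_i=Z(\Phi_i)$ and $Z'=Z(\Phi')$, where $\Phi_i$ and $\Phi'$ are the products of the following equivariant local functions. Identify the vertex $\mat yz01$ of the tree of $G_v$ with the disc $z+y\OO$.

(a) \emph{Places $v\nmid\n\dd$ outside $Q$.} If $\chi_i$ has conductor exponent $e\geq0$, then $\Phi_i$ equals $\chi_i(y)$ on the disc $y+y\varpi^e\OO$, for $y\in F_v^\times$, and vanishes on all other discs. The function $\Phi'$ takes the values $\pm1$ on the vertices whose maximal order contains $\OO_{E_v}$, and vanishes elsewhere. These vertices form a single $A'_v$-orbit. It is an apartment, a vertex, or two adjacent vertices, according as $v$ is split, inert or ramified in $E$. We take $\Phi'(1)=1$ for almost all $v$.

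(b) \emph{Places $v\mid\n\dd$.} The function $\Phi_i$ is supported on $A_vK_v$, and $\Phi_i(1)=1$. For $v\mid\n$, let $\Phi'$ be the translate of $\Phi_1=\Phi_2$ by an element conjugating $A_v$ to $A'_v$. For $v\mid\dd$, let $\Phi'$ be the characteristic function of $K'_v$.

For $v\mid\dd$, the set $G_v/K_v$ consists of oriented edges. Then $\Phi_i$ is supported on the edges of the standard apartment, all oriented the same way, and the edge between $y\OO$ and $y\varpi^{-1}\OO$ has weight $\chi_i(y)$. Thus $\beta_{v*}\Phi_i=\chi_i(v)\alpha_{v*}\Phi_i$, which proves that $Z_i\in N_i$.

(c) \emph{Places $v\in Q$.} Let $L$ be $F_v\times F_v$ for $G$, and $E_v$ for $G'$. It is unramified. Write $\OO_L=\OO[\omega]$. Since $V$ has odd index, we may scale $\omega$ so that $(\omega-\bar\omega)^2\in V$. Choose $g_0\in G_v$ that conjugates the regular representation of $L$, in the basis $(1,\omega)$, to the given embedding of $L$. For $G$, take $g_0\in\PGL_2(\OO)$. Let $\Psi_i$ and $\Psi'$ be the equivariant functions supported on $L^\times g_0K_v$ and equal to $1$ at $g_0$. Put $\Phi_i=W_v\Psi_i$ and $\Phi'=W_v\Psi'$.

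\section{Linking numbers as limits of finite sums}\label{s:linking}

Let $\rho$ be an even, smooth, compactly supported probability density on $\R$, and let $h=\hat\rho^{\,2}$. Then $h(0)=1$, and $0\le h<1$ elsewhere on $\R$. Let $P=h(\sqrt{\Box})$, where $\Box$ is the Hodge Laplacian. By finite propagation speed \cite{CGT}, $P$ has a smooth kernel on $\HH^3$ supported within a bounded distance of the diagonal. So it acts on all currents, and it commutes with $d$ and with isometries. On square integrable forms on $Y$ or $Y'$ it agrees with the operator given by the spectral theorem. There $P^k$ converges strongly, as $k\to\infty$, to the projection onto harmonic forms.

Let $(r,\theta,u)$ be cylindrical coordinates about $\LL$.

\begin{lemma}\label{l:thom}
For $k\geq1$ we have $\LL-P^k\LL=d\psi_k$, where $\psi_k=\phi_k(r)\,d\theta/2\pi$ and $\phi_k$ is smooth and compactly supported on $[0,\infty)$, with $\phi_k(0)=1$.
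\end{lemma}

\begin{proof}
The smooth $2$-form $P^k\LL$ is supported in a tube. It is invariant under $A(\C)$ and under $u\mapsto-u$, so it equals $f(r)\,dr\wedge d\theta$. The form $du$ is harmonic, so it is fixed by $P$. Pairing with $du$ on the quotient of $\HH^3$ by a translation along $\LL$ gives $2\pi\int_0^\infty f=1$. Take $\phi_k(r)=2\pi\int_r^\infty f$.
\end{proof}

\begin{lemma}\label{l:L2}
If $c$ is a balanced chain, then $Pc$ is square integrable.
\end{lemma}

\begin{proof}
At a point $(z,y)$ high in a cusp, each orthonormal component of $Pc$ is the integral over the periodic chain $b$ of the pullback, by $z'\mapsto(z'-z)/y$, of a fixed smooth compactly supported form on $\C$. The zeroth Fourier coefficient of $b$ vanishes and the others are bounded. By Poisson summation the integral is $O(y^{-N})$ for every $N$.
\end{proof}

Call two toric cycles $c_1,c_2$ \emph{separated} if they have no geodesic and no cusp in common. They may still cross. Let $\psi$ be $\psi_k$ or $*P^k\LL$. Since $\psi$ is $A(\C)$-invariant, it can be transported to any oriented geodesic. Let $\psi(c_2)$ be the sum of these forms over the geodesics of $c_2$, with their multiplicities, and put
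\[
I_\psi(c_1,c_2)=\int_{c_1}\psi(c_2).
\]
Only a compact part of $c_1$ lies within a given distance of $c_2$, so this is a finite sum over pairs of geodesics. Crossing points are omitted from the integral. A geodesic that crosses $\LL$ lies in a plane through $\LL$, so $\psi_k$ vanishes on it.

\begin{proposition}\label{p:limit}
Let $c_1,c_2$ be separated toric cycles on $Y$ or on $Y'$.
\begin{enumerate}
\item If both classes are torsion, then $\lim_k I_{\psi_k}(c_1,c_2)$ exists, is rational, and represents $\lk(c_1,c_2)$.
\item In general $\lim_k I_{*P^k\LL}(c_1,c_2)=\sum_\xi\int_{c_1}\xi\int_{c_2}\xi$, where $\xi$ runs over an orthonormal basis of real cuspidal harmonic $1$-forms.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $c_i=\partial\Sigma_i$, with $\Sigma_i$ as described after Lemma \ref{l:caps}. Then $\Sigma_1$ meets each bounded neighbourhood of $c_2$ in a relatively compact set. If $c_1$ and $c_2$ are disjoint, Lemma \ref{l:thom} and Stokes' theorem give
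\begin{equation}\label{e:stokes}
I_{\psi_k}(c_1,c_2)=\kappa-\int_{\Sigma_1}P^kc_2,
\end{equation}
with $\kappa=\Sigma_1\cdot c_2$.

If they cross, replace $c_1$ near each crossing by a small semicircle that avoids $c_2$, and modify $\Sigma_1$ by the corresponding half-disc. Let the radius tend to zero. The intersection number is eventually constant. Each geodesic through the crossing point contributes $\pm\frac12$ times its multiplicity to the integral over the semicircle, since the ends of the semicircle lie on opposite sides of it. So \eqref{e:stokes} still holds, with a rational number $\kappa$ that is independent of $k$. As $\frac12\in R$, this number represents $\lk(c_1,c_2)$.

The last term of \eqref{e:stokes} is $\pm\int P\Sigma_1\wedge P^{k-2}(Pc_2)$. By Lemma \ref{l:L2} the forms $P\Sigma_1$, $P\Sigma_2$ and $Pc_2=\pm dP\Sigma_2$ are square integrable. Since the metric is complete, $Pc_2$ is orthogonal to the square integrable harmonic forms. Hence $P^{k-2}(Pc_2)\to0$ in $L^2$, and the last term tends to zero.

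(2) We have $I_{*P^k\LL}(c_1,c_2)=\langle Pc_1,P^{k-2}Pc_2\rangle$. This tends to the inner product of the harmonic projections of $Pc_1$ and $Pc_2$. A square integrable harmonic $1$-form $\xi$ is cuspidal, hence rapidly decreasing, and $\langle Pc_i,*\xi\rangle=\int_{c_i}\xi$.
\end{proof}

\section{Counting pairs of geodesics}\label{s:count}

\subsection{Double cosets}
Write $D=E\oplus Ej$, with $jz=\bar zj$. For $\delta=\mat abcd$ and $\delta'=z_1+z_2j$, put
\[
x(\delta)=\frac{bc}{ad}=\frac{\delta(0)}{\delta(\infty)},\qquad x(\delta')=j^2\,\frac{N(z_2)}{N(z_1)}.
\]
Then $\det\delta=ad(1-x)$ and $\nu(\delta')=N(z_1)(1-x)$. The two invariants agree under any splitting of $D$ that carries $A'$ to $A$. Call an element \emph{regular} if $x\neq0,\infty$.

The groups $A\times A$ and $A'\times A'$ act freely on regular elements. The invariant $x$ identifies the regular double cosets with $F^\times-\{1\}$ and, by Hilbert's Theorem 90, with $j^2N(E^\times)-\{1\}$, respectively. The same holds over each $F_v$.

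At each finite place fix an operator $\tau_v$ as follows. It is any spherical Hecke operator in case (a) of \S\ref{ss:weights}. It is $W_vU_v^k\langle u\rangle$ for $v\in Q$, it is $w$ for $v=\q$, and it is the identity at the other places dividing $\n\dd$. For regular $\delta,\delta'$ put
\[
m_v(\delta)=\sum_{g\in G_v/K_v}\Phi_1(\delta^{-1}g)\,(\tau_v\Phi_2)(g),\qquad
m'_v(\delta')=\sum_{g\in G'_v/K'_v}\Phi'(\delta'^{-1}g)\,(\tau_v\Phi')(g).
\]
These are finite sums.

\begin{proposition}\label{p:local}
There are signs $\kappa_v$, independent of $\tau_v$ and almost all equal to $1$, such that
\[
\chi_1(\nu\delta)\,\eta(\delta(\infty))\,m_v(\delta)=\kappa_v\,\chi_1(\nu\delta')\,m'_v(\delta')
\]
whenever $\delta\in G_v$ and $\delta'\in G'_v$ are regular with the same invariant. If no $\delta'$ has the invariant of $\delta$, then $m_v(\delta)=0$.
\end{proposition}

\begin{proof}
Each side depends only on the double coset. If $v\notin Q$ splits in $E$, the two sides are the same sum.

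At least one of $\chi_1,\chi_2$ is unramified at $v$. If $\chi_1$ is ramified, then $\tau_v$ is self-adjoint, and we may exchange the indices while inverting $\delta$ and $\delta'$. This preserves $x$, $m_v$ and $m'_v$. It multiplies the factor on the left by $\eta(-ad\det\delta)=\eta(x-1)$, and the factor on the right by $\eta(1-x)$. So it changes $\kappa_v$ only by $\eta_v(-1)$.

We may therefore assume that $\chi_1$ is unramified. Multiply all the weights by $\chi_1\circ\nu$. This changes each double coset operator by the same sign on both sides, and reduces us to $\chi_1=1$ and $\chi_2=\eta$.

Put $y_1=\delta(0)$ and $y_2=\delta(\infty)$, so that $x=y_1/y_2$. Let $\cA$ be the apartment with ends $y_1,y_2$.

\smallskip\noindent\emph{Case 1: $v\mid\dd$.}
Here $\eta$ is unramified and nontrivial, and $\delta'$ exists exactly when $v(x)$ is odd. In that case $v(\nu\delta')\equiv v(1-x)$ is even exactly when $v(x)>0$. So $m'_v$ is the indicator of $v(x)>0$ if $\tau_v=1$, and of $v(x)<0$ if $\tau_v=w$.

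The apartment $\cA$ shares $|v(x)|$ edges with the standard one. The orientations agree exactly when $v(x)>0$. The weights of these edges alternate, and their sum is $\frac12\operatorname{sgn}(v(x))\,(\eta(y_1)-\eta(y_2))$. This proves the claim, with $\kappa_v=-1$ for $\tau_v=1$ and $\kappa_v=1$ for $\tau_v=w$.

\smallskip
In the remaining cases $D_v=\operatorname{End}_{F_v}(E_v)$, and we may take $j$ to be conjugation. Then $\delta'$ exists exactly when $\eta(x)=1$, and we may take $\delta'=1+zj$ with $N(z)=x$.

In Cases 2 and 3, the operator $\tau_v$ is given by a finitely supported function $f$ of the distance $d$ between vertices. Put $\tilde f(r)=f(r)+2\sum_{i\ge1}f(r+i)$. Summing first over $\cA$ gives
\begin{equation}\label{e:radial}
m_v(\delta)=\sum_{B}\Phi_2(B)\,\tilde f(d(B,\cA)),\qquad
\tilde f(r)-\tilde f(r+1)=f(r)+f(r+1).
\end{equation}
Let $o$ be the point of the tree given by the additive norm $\frac12v\circ N$ on $E_v$. It is the centre of the support of $\Phi'$. Comparing this norm with its translate in a common orthogonal basis gives
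\begin{equation}\label{e:distance}
d(o,\delta'o)=v(1-x)-\min_{s\in E_v^\times}v\bigl(N(1+z\bar s/s)\bigr).
\end{equation}
This is zero when $v(x)\ne0$.

\smallskip\noindent\emph{Case 2: $v\nmid\dd$ is inert and $v\notin Q$.}
If $v(x)=0$, the minimum in \eqref{e:distance} is zero, because $\bar s/s$ takes more than one value modulo $\varpi$. So $m'_v=f(r)$ with $r=\max(0,v(1-x))$.

This $r$ is also the distance from $\cA$ to the standard apartment. The nearest vertices of the latter form the segment from $y_1\OO$ to $y_2\OO$. Put $f_n=\tilde f(d(\varpi^n\OO,\cA))$. Then \eqref{e:radial} gives
\[
m_v=\tfrac12\sum_n(-1)^n(f_n-f_{n+1})
=\frac{\eta(y_1)+\eta(y_2)}2\sum_{i\ge0}(-1)^i\bigl(f(r+i)+f(r+i+1)\bigr).
\]
So $\eta(y_2)m_v=\frac12(1+\eta(x))f(r)$, as required.

\smallskip\noindent\emph{Case 3: $v$ is ramified in $E$.}
Let $e\ge1$ be the conductor exponent of $\eta$, which is also the exponent of the different. Suppose $v(x)=0$, and put $k=v_E(1+z)$. We have $v_E(\bar s/s-1)\ge e-1$, with equality for a uniformizer. So the minimum in \eqref{e:distance} is $\min(k,e-1)$. Also
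\[
1-x=\operatorname{Tr}(1+z)-N(1+z),\qquad v(\operatorname{Tr}(1+z))\ge\lfloor(k+e)/2\rfloor,
\]
which shows that $\min(k,e-1)=\min(v(1-x),e-1)$. Thus for every $x$ we have $d(o,\delta'o)=\max(0,r+1)$, where $r=v(1-x)-e$. Since $o$ is the midpoint of an edge,
\[
m'_v=\begin{cases}2f(0)+2f(1),&r<0,\\ f(r)+2f(r+1)+f(r+2),&r\ge0.\end{cases}
\]

Now group the discs $B=y+y\varpi^e\OO$ in \eqref{e:radial} according to their parent $B^+=y+y\varpi^{e-1}\OO$. The weights in each group sum to zero. Moreover $d(B,\cA)=d(B^+,\cA)+1$ unless $B$ contains $y_1$ or $y_2$. Hence
\[
m_v=\sum_{B\ni y_1\text{ or }y_2}\Phi_2(B)\Bigl(\tilde f(d(B,\cA))-\tilde f(d(B^+,\cA)+1)\Bigr).
\]
If $r<0$ there are two such discs, and they and their parents lie on $\cA$. This gives $(\eta(y_1)+\eta(y_2))(f(0)+f(1))$. If $r\ge0$, then $\eta(x)=1$ and there is one such disc, with $d(B,\cA)=r$ and $d(B^+,\cA)=r+1$. This gives $\eta(y_2)(\tilde f(r)-\tilde f(r+2))$. Both values are as claimed.

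\smallskip\noindent\emph{Case 4: $v\in Q$.}
Put $n=n_v$. We show that each side is the indicator of the condition
\begin{equation}\label{e:cond}
1-x\in u\varpi^{n+k}V.
\end{equation}
Note that this condition forces $x$ to be a norm from $E_v$. We treat the two sides together, in the basis $(1,\omega)$ of $L$ from \S\ref{ss:weights}(c). Let $\gamma=z_1+z_2j$ be $g_0^{-1}\delta g_0$ or $g_0^{-1}\delta'g_0$.

The sum pairs a translate of one function $\Psi$ with $U_v^k\langle u\rangle W_v$ applied to the other. So it counts, with weights, the pairs $s_1,s_2\in L^\times/F_v^\times(1+\varpi^n\OO_L)$ such that
\[
s_2^{-1}\gamma s_1\in C=K_v\mat01{u\varpi^{n+k}}0K_v.
\]
By row and column operations, $C$ consists of the classes of integral matrices that are congruent to $\mat0b00$ modulo $\varpi^n$, with $b$ a unit and $-\det/b^2\in u\varpi^{n+k}V$.

The matrix $\mat0100$ is $(\omega-\bar\omega)^{-1}(1-j)$. So a representative $z_1+z_2j$ of this shape has $N(z_1)\equiv-b^2/(\omega-\bar\omega)^2$ modulo $\varpi^n$. As $(\omega-\bar\omega)^2\in V$, every element of $C$ satisfies \eqref{e:cond}.

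Conversely, assume \eqref{e:cond}. Choose $z\in-1+\varpi^n\OO_L$ of norm $x$, and represent the double coset by $\gamma=(\omega-\bar\omega)^{-1}(1+zj)\in C$. Suppose that $s_2^{-1}\gamma s_1\in C$ too. Its two $L$-components are units up to a common scalar, so $s_1,s_2\in F_v^\times\OO_L^\times$. Comparing kernels and images modulo $\varpi^n$, we see that $s_1$ and $s_2$ preserve the line through $1$. So both classes are trivial. There is thus exactly one term, and its weight is $1$. On $G$ the corresponding $\delta$ has unit entries, so $\eta(\delta(\infty))=1$.
\end{proof}

\section{Comparisons between Jacquet--Langlands pairs}\label{s:compare}

\subsection{Proof of Theorem A}\label{ss:proofA}
For arbitrary $t_1,t_2\in\T$ consider the cycles
\[
c_1=Z(t_1\Phi_1),\quad c_2=Z(wWt_2\Phi_2),\qquad c_1'=Z(t_1\Phi'),\quad c_2'=Z(wWt_2\Phi').
\]
The purpose of $w$ is to separate them. A cusp of $Y$ is the class of a pair $(y,g)$ with $y\in\mathbf P^1(F)$. Each of the edges $g_\p,g_\q$ points either towards $y$ or away from it. At a cusp of $c_1$ the two edges behave alike, and at a cusp of $c_2$ they behave differently. So $c_1$ and $c_2$ share no cusp, and hence no geodesic.

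A geodesic common to $c'_1$ and $c'_2$ would give an element of $E^\times\cup E^\times j$ whose norm has even valuation at $\p$ and odd valuation at $\q$. But both valuations are even on $E^\times$, and both are odd on $E^\times j$.

So only regular double cosets occur when we unfold $I_\psi$. Move $t_1$ to the other side by adjointness. By linearity we may suppose that $wWt_1t_2=\prod\tau_v$ is as in \S\ref{s:count}. Let $\LL_x$ be the geodesic from $x$ to $1$. Then
\[
I_\psi(c_1,c_2)=\sum_{\delta}\Bigl(\prod_v m_v(\delta)\Bigr)\int_{\LL_{x(\delta)}}\psi,\qquad
I_\psi(c'_1,c'_2)=\sum_{\delta'}\Bigl(\prod_v m'_v(\delta')\Bigr)\int_{\LL_{x(\delta')}}\psi,
\]
where the sums run over regular double cosets over $F$.

If $x(\delta)\notin j^2N(E^\times)$, then by the Hasse norm theorem the same is true at some finite place, and the term vanishes. Otherwise we multiply the identities of Proposition \ref{p:local} over all $v$. The characters are trivial on $F^\times$ and at infinity, so they disappear. With $\kappa=\prod\kappa_v$ we obtain
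\begin{equation}\label{e:RTF}
I_\psi(c_1,c_2)=\kappa\,I_\psi(c'_1,c'_2).
\end{equation}

If $t_1,t_2$ kill $H_1(Y,\Q)$, then they kill $H_1(Y',\Q)$ by the classical correspondence \cite{JL}. Proposition \ref{p:limit}(1) now gives
\begin{equation}\label{e:recip}
[t_1Z_1,wt_2Z_2]=\kappa\,[t_1Z',wt_2Z'].
\end{equation}
For $Q=\emptyset$ this is Theorem A.\qed

\subsection{Proof of Theorem B}\label{ss:proofB}
We continue to allow a set $Q$. In place of ``non-Eisenstein'' we assume only that
\begin{equation}\label{e:boundary}
H_1(\partial Y,\Z_\ell)_\m=0.
\end{equation}
By \cite[\S6.4]{CV}, this holds if $\m$ is not Eisenstein, and it holds for every $\m$ if $\n$ is squarefree and $Q$ is empty. Complete every module at $\m$, and put $H=H_1(Y,\Z_\ell)_\m$.

By \eqref{e:boundary}, $H$ injects into Borel--Moore homology with torsion-free cokernel. So Poincar\'e duality makes $[\ ,\ ]$ a perfect $\Q_\ell/\Z_\ell$-valued pairing on $H_\tors$. The same holds for the finite groups $H_1(Y^{(v)},\Z_\ell)_\m$ and for $H'_\tors$. Pullback is adjoint to pushforward, and $\chi_1(v)=-\chi_2(v)$ for $v\mid\dd$. Hence, inside $H_\tors$,
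\begin{equation}\label{e:perp}
O_1=(N_{2,\tors})^\perp,\qquad O_2=(N_{1,\tors})^\perp.
\end{equation}
All these modules are stable under $w$.

The space $H\otimes\Q=M_i\otimes\Q$ is cuspidal and new at $\dd$. So it is isomorphic to $H'\otimes\Q$, by \cite{JL}. Let $J\subset\T\otimes\Z_\ell$ be its annihilator. Then $J$ contains $\Ann(M_i)$ and $\Ann(H')$.

The identity \eqref{e:recip} holds for the $\m$-components whenever $t_1,t_2\in J$. Indeed, after multiplication by a projector to the $\m$-components, $t_i$ kills $H_1(Y,\Q_\ell)$. It is then a $\Z_\ell$-combination of elements of $\T$ that kill $H_1(Y,\Q)$.

(1) Let $t\in\Ann(M_1)$. Then $tZ_1\in O_1$, so $[tZ_1,wJZ_2]=0$ by \eqref{e:perp}. Hence $[tZ',wJZ']=0$. Since $Z'$ generates $H'$, we have $JZ'=H'_\tors$. So $tZ'=0$, and $t$ kills $H'$. The argument for $M_2$ is symmetric.

(2) We prove the slightly stronger statement
\begin{equation}\label{e:stronger}
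J\cap\Ann(Z')\subset\Ann(M_i).
\end{equation}
Let $t\in J$ kill $Z'$. Then $[tZ_1,wJZ_2]=0$ by \eqref{e:recip}, and $[tZ_1,O_2]=0$ by \eqref{e:perp}. Since $Z_2$ generates $M_2$ and $O_2$ is finite, $N_{2,\tors}=wJZ_2+(N_2\cap O_2)$. So $tZ_1\in O_1$, and $t$ kills $M_1$. Again $M_2$ is symmetric.

(3) The three modules are cyclic and have the same annihilator.\qed

\subsection{Relation with the space of newforms}\label{ss:new}
Consider a joint eigenspace $w_v=\epsilon_v$ of the Atkin--Lehner involutions at $v\mid\dd$. If $\epsilon_v=\chi_i(v)$, the definition of $M_i$ divides out the classes old at $v$. If $\epsilon_v=-\chi_i(v)$, it takes the kernel of $\alpha_{v*}$ instead. The modules $M_1$ and $M_2$ make opposite choices at each $v$.

Suppose that $\m$ is old for at most one $v$. Then on each eigenspace one of $M_1,M_2$ is the $\dd$-new quotient of \cite{CV}. By \eqref{e:perp}, $M_1$ and $M_2$ vanish on the same eigenspaces. In Theorem B(3) they are cyclic, so at most one eigenspace is nonzero. Hence $H'$ is isomorphic to the new quotient.

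\subsection{Proof of Theorem B$^\dagger$}\label{ss:proofBd}
Write $H(\mathfrak a)=H_1(Y_0(\mathfrak a),\Z_\ell)$. Our assumption on $\ell$ excludes congruence homology and orbifold primes. So we may quote two results of \cite{CV} in the following form. The first is the numerical correspondence \cite[\S\S6.8, 7.5]{CV}:
\begin{equation}\label{e:CV}
|H_1(Y',\Z_\ell)|=\frac{|H(\n\p\q)|\,|H(\n)|^4}{|H(\n\p)|^2\,|H(\n\q)|^2}.
\end{equation}
The second is Ihara's lemma \cite[\S4.1]{CV}: the maps $(\alpha_*,\beta_*)$ that remove $\p$ or $\q$ from these levels are surjective. Dually, the maps $(\alpha^*,\beta^*)$ are injective.

Complete at $\m$, fix signs $\epsilon=(\epsilon_\p,\epsilon_\q)$, and put
\[
h_{\m,\epsilon}=\frac{|H(\n\p\q)^{\epsilon}|\,|H(\n)|}{|H(\n\p)^{\epsilon_\p}|\,|H(\n\q)^{\epsilon_\q}|}.
\]
We claim that $|M_1^\epsilon|\ge h_{\m,\epsilon}$.

If $M_1^\epsilon$ is a kernel at both primes, it is the kernel of the map from $H(\n\p\q)^\epsilon$ to the fibre product $H(\n\p)^{\epsilon_\p}\times_{H(\n)}H(\n\q)^{\epsilon_\q}$. The claim follows from the surjectivity. The case of two quotients is dual.

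If it is a kernel at $\p$ and a quotient at $\q$, then $|N_1^\epsilon|=|H(\n\p\q)^\epsilon|/|H(\n\q)^{\epsilon_\q}|$. By the injectivity, $N_1^\epsilon\cap O_1$ is a copy of $\ker(H(\n\p)^{\epsilon_\p}\to H(\n))$. So here the claim holds with equality. The last case is symmetric.

The product of all the $h_{\m,\epsilon}$ is the right side of \eqref{e:CV}. Since $J$ is now the unit ideal, \eqref{e:stronger} shows that $M_{1,\m}$ is a quotient of the submodule $\T_\m Z'$ of $H_1(Y',\Z_\ell)_\m$. Therefore
\[
|H_1(Y',\Z_\ell)|\le\prod_\m|M_{1,\m}|\le\prod_\m|\T_\m Z'|\le|H_1(Y',\Z_\ell)|.
\]
Equality holds throughout, so $H_1(Y',\Z_\ell)_\m=\T_\m Z'\cong M_{1,\m}$.\qed

\section{Raising the level}\label{s:raising}

We now restore $Q$ to the notation. Let $X$ be one of $Y$, $Y'$, $Y^{(v)}$ and $\partial Y$. Let $X_Q$ be its cover with the level structure at $Q$, and let $X_0(Q)$ be its cover with $\Gamma_0(v)$-structure at each $v\in Q$. Let $\alpha:X_0(Q)\to X$ send each oriented edge to its source. Homology has coefficients in $\Z_\ell$.

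Let $\m\subset\T_Q$ be a maximal ideal containing $\ell$, with $U_v(U_v^2-1)\notin\m$ for $v\in Q$. Let $\m_0$ be its intersection with $\T^Q=\Z[T_v:v\nmid\n\dd,\ v\notin Q]$.

\begin{lemma}\label{l:control}
Suppose that $H_0(X)_{\m_0}=0$.
\begin{enumerate}
\item If $H_1(X)_{\m_0}=0$, then $H_1(X_Q)_\m=0$.
\item If one of $Z_1,Z_2,Z'$ generates $H_1(X)_{\m_0}$ over $\T^Q\otimes\Z_\ell$, then the corresponding cycle on $X_Q$ generates $H_1(X_Q)_\m$ over $\T_Q\otimes\Z_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $\Gamma_0(v^n)$-structure is a path of length $n$ without backtracking, and $U_v$ moves it one step forward in all possible ways.

For $n=1$ we have $U_v=\alpha_v^*\beta_{v*}-w_v$, and so $\beta_v^*=\alpha_v^*T_v-U_v\alpha_v^*$. The first formula shows that $U_v^2=1$ modulo the images of $\alpha_v^*$ and $\beta_v^*$. So this quotient vanishes at $\m$. By the second formula and induction on $Q$, the image of $\alpha^*H_i(X)_{\m_0}$ generates $H_i(X_0(Q))_\m$ under the $U_v$.

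Projection of a path to its last edge commutes with $U_v$. Its composite, in either order, with pullback along the first edge is $U_v^{n-1}$. So it is an isomorphism on homology at $\m$.

It follows that the $\Delta$-coinvariants of $H_0(X_Q)_\m$ vanish. Hence $H_0(X_Q)_\m=0$, by Nakayama's lemma. The spectral sequence of the $\Delta$-covering then shows that pushforward identifies the $\Delta$-coinvariants of $H_1(X_Q)_\m$ with $H_1(X_0(Q))_\m$. Another use of Nakayama's lemma proves (1).

For (2), it remains to check that the cycle on $X_Q$ pushes forward to a unit multiple of $\alpha^*$ of the cycle on $X$. This is a local question. Let $\Phi^0$ be the spherical weight at $v\in Q$. Let $\Phi^{\mathrm{out}}$ be the restriction of $\alpha_v^*\Phi^0$ to the edges that leave the support of $\Phi^0$.

The support of the weight in \S\ref{ss:weights}(c) maps bijectively to the paths of length $n_v$ that begin with such an edge. So this weight pushes forward to $\pm U_v^{n_v-1}\Phi^{\mathrm{out}}$. If the local torus is nonsplit, then $\Phi^{\mathrm{out}}=\alpha_v^*\Phi^0$. If it is split, let $\chi=\pm1$ be the ratio of consecutive values of $\Phi^0$ along the apartment. Write $\alpha_v^*\Phi^0=\Phi^{\mathrm{out}}+\Phi^++\Phi^-$, where $\Phi^\pm$ are carried by the two orientations of the apartment. Then $U_v\Phi^\pm=\chi(\Phi^\pm+\Phi^{\mathrm{out}})$, whence
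\[
(U_v+\chi)\Phi^{\mathrm{out}}=(U_v-\chi)\alpha_v^*\Phi^0.
\]
The operators $U_v$ and $U_v\pm1$ are units at $\m$.
\end{proof}

\subsection{Proof of Theorem C}
We use the theorem of Friedberg and Hoffstein \cite[Theorem B]{FH}. Prescribe the components of a quadratic character $\chi$ at finitely many places, in such a way that $\pi\otimes\chi$ can have root number $1$. The theorem says that $L(\frac12,\pi\otimes\chi)\ne0$ for infinitely many such $\chi$.

If $\chi$ is unramified at $\n\dd$, the root number is $\chi(\n\dd)\,\varepsilon(\pi)$. Since $\dd$ has a positive even number of prime factors, we can choose first $\chi_1$ and then $\chi_2$ so that the pair is admissible and both central values are nonzero. This choice does not depend on $\lambda$.

Let $\xi$ be the harmonic form on $Y$ given by the new vector of $\pi$. The period $\int_{Z_i}\xi$ is Hecke's zeta integral at the central point. Its local factors are the local $L$-factors, multiplied by nonzero Gauss sums at the conductor of $\chi_i$ and by a nonzero constant at infinity. So both periods are nonzero.

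Now apply \eqref{e:RTF} and Proposition \ref{p:limit}(2) with $Q=\emptyset$ and $t_1=1$. By linearity we may take for $t_2\in\T\otimes\R$ the projector to $\pi$. The left side tends to $\pm\int_{Z_1}\xi\int_{Z_2}\xi/\|\xi\|^2\neq0$. Hence $Z'$ also has a nonzero $\pi$-component.

By strong multiplicity one, the theory of newforms and \cite{JL}, the $\pi$-parts of $H_1(Y,\Q)$ and $H_1(Y',\Q)$ are lines over the Hecke field. The eigenvalues of $\pi$ occur in none of
\[
H_0(X,\Q),\qquad H_1(Y^{(v)},\Q),\qquad H_1(\partial Y,\Q).
\]
The image of $\T$ acting on the sum of all the corresponding integral homology groups is finite over $\Z$. So it is generated by finitely many $T_v$.

Every prime of $Q$ has norm at least $\ell$. So for large $\ell$ the set $Q$ contains none of these finitely many primes, and is prime to the conductors of the $\chi_i$. Consequently, for all but finitely many $\lambda$ and for every $Q$, the following hold.
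\begin{itemize}
\item Each of $Z_1,Z_2$ generates $H_1(Y)_{\m_0}$, and $Z'$ generates $H_1(Y')_{\m_0}$.
\item The groups $H_0(X)_{\m_0}$, $H_1(Y^{(v)})_{\m_0}$ and $H_1(\partial Y)_{\m_0}$ vanish.
\end{itemize}
Lemma \ref{l:control} carries these statements to level $Q$. There \eqref{e:boundary} holds, $M_{i,\m}=H_1(Y_Q)_\m$, and the three cycles are generators. Theorem B(3), as proved in \S\ref{ss:proofB}, gives the isomorphism.\qed

\section{Further questions}\label{s:questions}

\begin{enumerate}
\item \textbf{Do the cycles generate?} The hypothesis of Theorem B has two parts. One is that the modules are cyclic, which is a form of the multiplicity one conjecture of \cite[\S2.2]{CV}. The other is that some admissible pair gives cycles that are nonzero modulo $\m$. A closely related statement is assumed in \cite[\S5.5]{CV}. Closed geodesics do generate $H_1(Y')$, but a genus cycle is a sum over a whole class group, and we cannot exclude cancellation.

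\item \textbf{What about two compact manifolds?} Let $Z_{ab}$ be the genus cycle of a pair $(\chi_a,\chi_b)$. Waldspurger's formula suggests an identity between $\lk(Z_{12},tZ_{34})$ and $\lk(Z_{13},tZ_{24})$, computed on two different quaternion algebras. Theorem A corresponds to $\chi_1=\chi_2$ and $\chi_3=\chi_4$. The general case would apply over any field with one complex place.

\item \textbf{Can other cases of functoriality be reached?} A comparison of relative trace formulas may have a torsion version whenever its cycles have dimensions adding up to one less than that of the ambient manifold. Quadratic base change is a natural candidate.
\end{enumerate}

\end{document}
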